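\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\R}{\mathbb{R}}

\title{Lanczos is optimal for low-rank approximation\\ of arbitrary matrix functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many products with a symmetric matrix $A$ does it take to compute a near-optimal rank $k$ approximation to $f(A)$? Persson, Meyer, and Musco (SIMAX 2025) showed that an operator monotone $f$ costs no more than $A$ itself. For other functions, the available results are error bounds for particular algorithms.

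We answer the question in the operator norm for \emph{every continuous function and every spectral profile}, including the leading constant, when the dimension is large compared with the other parameters. A profile specifies the $k$ dominant eigenvalues and a set containing the remaining ones. The answer is an explicit ratio of Green's functions. It is attained by single-vector Lanczos on a slightly perturbed matrix, which knows neither $f$ nor the profile, and no adaptive randomized algorithm does better even if it knows both. The worst-case cost of each function follows. For operator monotone $f$ we also prove the sharp residual bound $\|f(A)X-Xf(B)\|_2\le f(\|AX-XB\|_2)$ for contractions $X$, a question that goes back to Pedersen and to Bhatia and Kittaneh.
\end{abstract}

\section{Introduction}

Let $A\in\R^{n\times n}$ be symmetric. Low-rank approximations to a matrix function $f(A)$ are used to estimate traces and diagonals, to compress heat kernels, and to isolate a window of the spectrum. Usually $A$ is available only through matrix-vector products, and a single product with $f(A)$ takes many of them.

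The funNystr\"om method of Persson and Kressner \cite{PK} avoids products with $f(A)$ by applying $f$ to a low-rank approximation of $A$. Persson, Meyer, and Musco \cite{PMM} proved that, for operator monotone $f$, this turns any near-optimal Nystr\"om approximation into a near-optimal approximation to $f(A)$. That principle has limits: in the operator norm it fails already for the concave function $\min\{x,1\}$ \cite{CS}. For general $f$, the state of the art is the Krylov-aware block method of Chen and Hallman \cite{CH}, analyzed by Persson, Chen, and Musco \cite{PCM}. These works do not tell us what a given function must cost, or whether a method designed for that function and for the spectrum at hand could be faster. We settle both questions.

\subsection{Spectral profiles and the Lanczos approximation}

We describe spectra by an inclusion set and outliers, as is customary for Krylov methods \cite{DTT}. A \emph{profile} $\mathcal P=(E;\lambda_1,\dots,\lambda_k)$ of resolution $\rho$ consists of
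\begin{itemize}
\item a nonempty union $E\subset[-1,1]$ of disjoint closed intervals, each of length at least $\rho$;
\item outliers $\lambda_1\ge\dots\ge\lambda_k$ in $[-1,1]$, each at distance at least $\rho$ from $E$.
\end{itemize}
Outliers may be repeated or arbitrarily close to each other, and they may lie between the intervals. We write $\mathcal A_n(\mathcal P)$ for the symmetric $n\times n$ matrices that have the eigenvalues $\lambda_1,\dots,\lambda_k$ and $n-k$ further eigenvalues in $E$.

Let $g(z,w)$ be the Green's function of $\overline{\mathbb C}\setminus E$, with $g(w,w)=\infty$, and let $g(z)=g(z,\infty)$. Our results are stated in terms of
\begin{equation}\label{eq:qstar}
q_\star=\max_{1\le i\le k}\ \frac{1}{g(\lambda_i)}\sum_{j=1}^k\min\{h,\ g(\lambda_i,\lambda_j)\},\qquad h=\tfrac12\ln n .
\end{equation}

Algorithm~\ref{alg} runs Lanczos on a perturbation of $A$ and keeps the directions that have converged. It uses a GOE matrix $Z$, that is, a symmetric matrix with independent $N(0,1)$ entries above the diagonal and $N(0,2)$ entries on it. Once $f$ and $k$ are chosen, we form
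\begin{equation}\label{eq:F}
F=\big(Wf(\Theta)W^T\big)_{(k)}
\end{equation}
by keeping the $k$ columns of $W$ on which $|f(\Theta)|$ is largest. As in funNystr\"om, this takes no further products with $A$.

\begin{algorithm}[h]
\caption{Perturbed Lanczos}\label{alg}
\textbf{input:} Symmetric $A$ with $\|A\|_2\le1$. Number of products $q$. Integer $N$.\\
\textbf{output:} $W$ with orthonormal columns and diagonal $\Theta$.
\begin{algorithmic}[1]
\State Set $\nu=N^{-20}$ and $A'=A+\nu Z/\sqrt n$. Draw $x_0\sim N(0,I)$.
\State Run $q$ Lanczos steps on $A'$ from $x_0$. This gives $A'V=VT+vr^T$, where $V$ is an orthonormal basis for $\mathcal K_q=\operatorname{span}\{x_0,\dots,(A')^{q-1}x_0\}$ and $v$ is a unit vector orthogonal to $\mathcal K_q$.
\State Cut $\R$ into bins of length $\nu$, with a uniformly random offset. For a bin $J$, let $\mathcal Y_J$ be the span of the eigenvectors of $T$ with eigenvalues in $J$, and let $r_J$ be the projection of $r$ onto $\mathcal Y_J$.
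\State Set $\mathcal W_J=\mathcal Y_J$ if $\|r_J\|_2\le\nu$, and $\mathcal W_J=\mathcal Y_J\cap r_J^\perp$ otherwise.
\State \textbf{return} $W$, which collects orthonormal bases of all the spaces $V\mathcal W_J$, and $\Theta$, which lists the midpoints of the corresponding bins.
\end{algorithmic}
\end{algorithm}

\subsection{Our Contributions}

One integer $N$ bounds all parameters other than the dimension. For a sufficiently large absolute constant $C_0$, we assume
\begin{equation}\label{eq:N}
N\ge\max\{C_0,\ k,\ 1/\rho,\ \ln n\},\qquad n\ge N^{C_0},\qquad\text{and set}\quad\kappa=\frac{\ln N}{\ln n}.
\end{equation}
Our main result is that $q_\star$ products are necessary and sufficient.

\begin{theorem}\label{thm:main}
Let $\mathcal P$ be a profile and assume \eqref{eq:N}. Let $\delta\ge1/N$, and let $f:[-1,1]\to[-1,1]$ be uniformly within $\delta/10$ of an $N$-Lipschitz function. Let the tolerance $\tau$ satisfy
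\[
\max_{x\in E}|f(x)|+\delta\ \le\ \tau\ \le\ \min_j|f(\lambda_j)|-\delta .
\]
The following hold for an absolute constant $C$.
\begin{enumerate}
\item[(i)] Let $(1+C\kappa)q_\star\le q\le N^5$. For every $A\in\mathcal A_n(\mathcal P)$, with probability at least $1-C/N$, Algorithm~\ref{alg} gives
\[
\|f(A)-F\|_2\le\|f(A)-f(A)_{(k)}\|_2+\delta\le\tau .
\]
\item[(ii)] Let $q\le(1-C\kappa)q_\star$. Consider any randomized algorithm that makes $q$ adaptive products and returns a matrix $F$ of rank at most $N$. There is an $A\in\mathcal A_n(\mathcal P)$ on which it achieves $\|f(A)-F\|_2\le\tau$ with probability at most $1/N$.
\end{enumerate}
\end{theorem}

We always have $q_\star\le4N^4$, so the range in (i) is not empty. Every continuous $f$ meets the smoothness condition for large enough $N$. The two bounds agree up to a constant factor once $n$ exceeds a fixed power of $N$. They agree up to a factor $1+o(1)$ when $N=n^{o(1)}$.

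The algorithm in (ii) may be designed for $f$ and $\mathcal P$, may restart, deflate, or change its block size, and may return a rank larger than $k$. Algorithm~\ref{alg} uses none of this freedom and still matches it. Note also that $f$ does not appear in \eqref{eq:qstar}. The function determines which eigenvalues are dominant, but how hard it is to approximate by polynomials plays no further role. Table~\ref{table} gives some values of $q_\star$. On the last profile in the table, block Krylov iteration loses a factor of order $k$ for every block size at which it succeeds.

\begin{table}[h]
\centering
\caption{The optimal number of products for four profiles. The last row is for $k\geq2$ and $n$ large; see Example~\ref{ex:block}.}\label{table}
\begin{tabular}{@{}lll@{}}\toprule
$E$ & Outliers & $q_\star$\\\midrule
$[0,a]$ & $k$ copies of $b>a$ & $k\ln n\,/\,(4\arcosh\sqrt{b/a})$\\
$[-1,-a]\cup[a,1]$ & $k$ copies of $0$ & $k\ln n\,/\,(2\artanh a)$\\
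$[0,\frac12]$ & equally spaced in $[\frac34,1]$ & $\Theta(k+\ln n)$\\
$[0,\frac12]$ & $\frac12(1+k^{-2})$ and $k-1$ copies of $1$ & $\Theta(k\ln n)$\\\bottomrule
\end{tabular}
\end{table}

Passing to the worst case over all spectra gives the cost of each function. Fix a nondegenerate closed interval $K\subset[-1,1]$, a continuous $f:K\to[-1,1]$, a rank $k$, and $\varepsilon,\delta\in(0,1]$. Let $Q_n$ be the least number of products with which a randomized algorithm finds, with probability $2/3$ on every symmetric $A$ with spectrum in $K$, a matrix $F$ of rank at most $k$ such that
\[
\|f(A)-F\|_2\le(1+\varepsilon)\|f(A)-f(A)_{(k)}\|_2+\delta .
\]
For $\sigma>\min_K|f|$, let $g_\sigma$ be the Green's function with pole at infinity for $E_\sigma=\{x\in K:|f(x)|\le\sigma\}$. Define
\[
\Gamma(\delta)=\inf\big\{g_\sigma(x):\ \sigma>\min_K|f|,\ x\in K,\ |f(x)|>(1+\varepsilon)\sigma+\delta\big\},
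\]
and assume that the infimum is over a nonempty set.

\begin{corollary}\label{cor:worst}
For every $0<\delta'<\delta$,
\[
\frac{k}{2\Gamma(\delta)}\le\liminf_{n\to\infty}\frac{Q_n}{\ln n}\le\limsup_{n\to\infty}\frac{Q_n}{\ln n}\le\frac{k}{2\Gamma(\delta')} .
\]
The upper bound is attained by Algorithm~\ref{alg}. Since $\Gamma$ is monotone, $Q_n\sim k\ln n/(2\Gamma(\delta))$ for all but countably many $\delta$.
\end{corollary}

The upper bounds rest on a transfer principle: an approximate invariant subspace of $A$ is also one of $f(A)$, however it was found. For operator monotone functions we prove this principle with the sharp constant.

\begin{theorem}\label{thm:comm}
Let $A,B\succeq0$ and let $X$ be a matrix of compatible size with $\|X\|_2\le1$. For every continuous operator monotone $f:[0,\infty)\to[0,\infty)$,
\[
\|f(A)X-Xf(B)\|_2\le f\big(\|AX-XB\|_2\big).
\]
\end{theorem}

The case $X=I$ is the inequality \cite[Theorem X.1.1]{Bhatia} behind the operator norm result of \cite{PMM}. Whether it extends to all contractions with constant one is a question of Pedersen \cite{Ped} and of Bhatia and Kittaneh \cite{BK}. To our knowledge, the best previous constant was about $1.02$ \cite{Her}.

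\paragraph{Earlier work.}
The lower bounds closest to ours concern $f(x)=x$ and worst-case spectra. Simchowitz, El Alaoui, and Recht \cite{SAR} treat principal component analysis of deformed Wigner matrices. Bakshi and Narayanan \cite{BN} prove an $\Omega(\log n/\sqrt\varepsilon)$ bound for rank one approximation. Zhang et al.\ \cite{Zhang} obtain the product of the rank and accuracy costs, up to logarithmic factors. See \cite{CEMMU,DEM} for other recent work on this model.

We borrow the high-multiplicity Chebyshev spectrum of \cite{BN} and a form of the simulation lemma of Chewi et al.\ \cite{Chewi}. That lemma places an adaptive algorithm inside a block Krylov space of quadratically larger size, so it bounds only the depth. Our new step is to bound the degree of certain \emph{determinants} by the total number of products, and to expand the identity matrix in these determinants.

For upper bounds, block Krylov iteration was analyzed in \cite{MM}. Perturbing $A$ so that a single starting vector suffices, and using Minami's estimate to do so, is an idea of Meyer, Musco, and Musco \cite{MMM}. Potential theory is a classical tool for Lanczos convergence \cite{DTT,Kui}. The reason our two bounds meet is that a GOE perturbation splits clustered outliers at the scale $n^{-1/2}$, which is exactly the scale at which \eqref{eq:qstar} is truncated.

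\paragraph{Scope.}
We count products with $A$ in exact arithmetic. Other work, including products with the dense matrix $Z$, is not counted. The lower bound is for the operator norm, and it uses the freedom to place the $n-k$ remaining eigenvalues anywhere in $E$. We have not optimized the powers of $N$.

\subsection{Notation}

We write $\sigma_i(M)$ for the $i$th largest singular value and $M_{(k)}$ for a best rank $k$ approximation. The operator and Frobenius norms are $\|\cdot\|_2$ and $\|\cdot\|_F$. The set of real numbers within distance $t$ of $E$ is $E^{t}$. Functions on an interval are extended to $\R$ by constants, and Green's functions are extended by zero on $E$. The letter $C$ denotes absolute constants that may change between occurrences. The constant $C_0$ is chosen last, so that $N$ exceeds any of them and $C\kappa\le1/2$. Throughout,
\[
\nu=N^{-20},\qquad s=\nu/\sqrt n,\qquad\gamma=sN^{-5}.
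\]

\section{Good invariant subspaces imply good approximations to $f(A)$}\label{sec:transfer}

The results in this section are deterministic and do not depend on how $W$ and $\Theta$ were computed.

\subsection{Subspaces to approximations: General functions}

\begin{lemma}\label{lem:transfer}
Let $W$ have orthonormal columns, let $\Theta$ be diagonal, and put $P=WW^T$ and $\Delta=f(A)W-Wf(\Theta)$. Let $t\ge\sigma_{k+1}(f(A))$, and let $U_t$ be an orthonormal eigenbasis for the eigenvalues of $A$ with $|f(\lambda)|>t$. Then $F$ in \eqref{eq:F} satisfies
\[
\|f(A)-F\|_2\le t+3\|\Delta\|_2+\|f(A)\|_2\,\|(I-P)U_t\|_2^2 .
\]
If $f$ is uniformly within $a$ of an $L$-Lipschitz function, then $\|\Delta\|_2\le2a+L\|AW-W\Theta\|_F$.
\end{lemma}

\begin{proof}
Let $M=f(A)$ and $M_0=Wf(\Theta)W^T+(I-P)M(I-P)$. Then
\[
M-M_0=\Delta W^T+W\Delta^T(I-P),
\]
so $\|M-M_0\|_2\le2\|\Delta\|_2$. The matrix $M_0-F$ is block diagonal with respect to $P$. Its first block has norm $\sigma_{k+1}(MW-\Delta)\le t+\|\Delta\|_2$. Its second block has norm at most $t+\|M\|_2\|(I-P)U_t\|_2^2$, as we see by splitting $M$ along $\range(U_t)$ and its complement. This proves the first claim.

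In an eigenbasis of $A$, the entries of $\Delta$ are $(f(\lambda_i(A))-f(\Theta_{jj}))W_{ij}$. Hence $\|\Delta\|_F\le L\|AW-W\Theta\|_F$ if $f$ is $L$-Lipschitz. Changing $f$ by at most $a$ changes $\Delta$ by at most $2a$ in the operator norm.
\end{proof}

\subsection{Subspaces to approximations: Operator monotone functions}

Theorem~\ref{thm:comm} gives $\|\Delta\|_2\le f(\|AW-W\Theta\|_2)$ for $A,\Theta\succeq0$, with no smoothness parameter. It is not needed in later sections. Its proof uses the following fact about the top eigenvector of a commutator.

\begin{lemma}\label{lem:energy}
Let $H\succeq0$, let $Y$ be Hermitian with $\|Y\|_2\le1$, and let $D=\mathrm i(HY-YH)$. If $\psi$ is a unit vector with $D\psi=\|D\|_2\psi$, then $\psi^*H\psi\ge\|D\|_2/2$.
\end{lemma}

\begin{proof}
By scaling $H$ we may assume $\|D\|_2=1$, so that $D\succeq2\psi\psi^*-I$. Put $t=\sqrt2/4$ and $m=(2-\sqrt2)/4$. Expanding $(H-m-\mathrm itY)^*(H-m-\mathrm itY)\succeq0$ gives $tD\preceq(H-m)^2+t^2$. Since $m^2+t^2+t=1/2$,
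\[
2t\,\psi\psi^*\preceq H^2-2mH+\tfrac12 .
\]
Equivalently, $\psi^*\phi(H)\psi\le1$ for $\phi(x)=2t/(x^2-2mx+\frac12)$. With $b=2\sqrt2-2$, direct expansion shows that
\[
\phi(x)-1-b\big(\tfrac12-x\big)=\frac{b\,x(x-1)^2}{x^2-2mx+\frac12}\ge0\qquad(x\ge0).
\]
Therefore $1\ge1+b(\frac12-\psi^*H\psi)$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
Let $H=\left[\begin{smallmatrix}A&0\\0&B\end{smallmatrix}\right]$ and $Y=\left[\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right]$. For $u\ge0$ put $H_u=H(I+uH)^{-1}$ and $D_u=\mathrm i(H_uY-YH_u)$. The diagonal blocks of $D_u$ vanish, so its largest eigenvalue is
\[
c(u)=\|D_u\|_2=\|A(I+uA)^{-1}X-XB(I+uB)^{-1}\|_2 .
\]
From $\frac{d}{du}H_u=-H_u^2$ we get $\frac{d}{du}D_u=-(H_uD_u+D_uH_u)$. The function $c$ is locally Lipschitz. Its right derivative is the maximum of $-2c(u)\,\psi^*H_u\psi$ over the unit top eigenvectors $\psi$ of $D_u$. By Lemma~\ref{lem:energy} this is at most $-c(u)^2$, and so
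\[
c(u)\le\frac{c(0)}{1+uc(0)} .
\]
By L\"owner's theorem \cite[Section V.4]{Bhatia}, $f(x)=f(0)+\int_{[0,\infty)}\frac{x}{1+ux}\,d\mu(u)$ for a positive measure $\mu$. Integrating the last inequality against $\mu$ finishes the proof.
\end{proof}

\section{Good polynomials imply good invariant subspaces}\label{sec:upper}

In this section we prove Theorem~\ref{thm:main}(i). We fix a profile, assume \eqref{eq:N}, and let $A\in\mathcal A_n(\mathcal P)$. We first collect standard facts about Green's functions; see \cite{Ran} for background.

\begin{lemma}\label{lem:green}
\begin{enumerate}
\item[(i)] If a polynomial $p$ of degree at most $q$ is divisible by $\prod_j(z-w_j)$, with $w_j\notin E$, then $|p(z)|\le\max_E|p|\cdot\exp\big(qg(z)-\sum_jg(z,w_j)\big)$.
\item[(ii)] $g(z)\le C\sqrt{\dist(z,E)/\rho}$ for all $z$, and $g(\lambda_i)\ge\rho^2/8$. If $|z-\lambda_i|\le2\nu$, then $g(z)\ge(1-N^{-2})g(\lambda_i)$.
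\item[(iii)] On the set $\{z:|z|\le2,\ \dist(z,E)\ge\rho/2\}$ we have
\[
g(z,w)=-\ln|z-w|+g_0(z,w),
\]
where $|g_0|\le C\ln N$ and $g_0$ is $(2/\rho)$-Lipschitz in each variable.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply the maximum principle to $\ln|p|-qg+\sum_jg(\cdot,w_j)$.

(ii) The function $g$ is at most the Green's function of any single interval of $E$. This gives the first bound, and also $g(z)\le C\ln N$ for $|z|\le2$. For the second bound, apply (i) to $4-(z-\lambda_i)^2$. The third is Harnack's inequality on the disc of radius $\rho$ about $\lambda_i$.

(iii) The function $g(z,w)+\ln|z-w|-g(z)$ is bounded and harmonic in $z$, with boundary values $\ln|z-w|$. Thus $g_0(z,w)=g(z)+\int_E\ln|t-w|\,d\omega_z(t)$, where $\omega_z$ is harmonic measure. This gives the size bound and the Lipschitz bound in $w$. The bound in $z$ follows because $g_0$ is symmetric.
\end{proof}

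In particular, $q_\star\le8kh/\rho^2\le4N^4$.

\subsection{Polynomials to subspaces: Splitting the outliers}

We use Minami's estimate \cite{Min,CGK}. Let $H$ be a fixed real symmetric $k\times k$ matrix, and let $D$ be diagonal with independent entries whose densities are bounded by $b$. Then $H+D$ has two or more eigenvalues in a given interval of length $\ell$ with probability at most $C(bk\ell)^2$.

\begin{lemma}\label{lem:split}
With probability at least $1-C/N$, we have $\|A'-A\|_2\le3\nu$, and the spectrum of $A'$ consists of $n-k$ eigenvalues in $E^{3\nu}$ and $k$ eigenvalues $\lambda_j'$ such that $|\lambda_j'-\lambda_j|\le\nu$ and, for $i\ne j$,
\[
|\lambda_i'-\lambda_j'|\ge2\gamma,\qquad|\lambda_i'-\lambda_j'|\ge\frac{|\lambda_i-\lambda_j|-3sN}{1+N^{-2}} .
\]
\end{lemma}

\begin{proof}
The law of $Z$ is orthogonally invariant. In an eigenbasis of $A$ we can therefore write
\[
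A'=\begin{bmatrix}\Lambda_1+sZ_1&sY^T\\sY&B\end{bmatrix},\qquad B=\Lambda_2+sZ_2,
\]
where $\Lambda_1$ holds the outliers, $Z_1,Z_2$ are GOE, $Y$ is standard Gaussian, and the three are independent. By standard Gaussian bounds \cite{DS}, $\|Z\|_2\le3\sqrt n$ and $\|Z_1\|_2\le N$ except with probability $C/N$.

Let $\mu_1\ge\dots\ge\mu_k$ be the eigenvalues of $\Lambda_1+sZ_1$, so that $|\mu_j-\lambda_j|\le sN$. Cover $\bigcup_j[\lambda_j-sN,\lambda_j+sN]$ by $CkNs/\gamma$ intervals of length $8\gamma$, in such a way that any two of its points within $4\gamma$ of each other share an interval. We apply Minami's estimate conditionally on the off-diagonal part of $Z_1$. It shows that the $\mu_j$ are $4\gamma$-separated, except with probability $Ck^3N\gamma/s\le C/N$.

Now condition on $B$, with $\|Z_2\|_2\le3\sqrt n$. The intervals $I_j=[\lambda_j-\rho/2,\lambda_j+\rho/2]$ are at distance at least $\rho/4$ from the spectrum of $B$. On their union define
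\[
\Sigma(x)=s^2Y^T(x-B)^{-1}Y,\qquad m(x)=s^2\tr(x-B)^{-1}.
\]
Then $|m|\le4\nu^2/\rho$, and $|m(x)-m(y)|\le N^{-2}|x-y|$ by the resolvent identity. Each entry $\phi$ of $\Sigma-mI$ is a centered Gaussian quadratic form, and
\[
\mathbb E|\phi(x)|\le Cs\nu/\rho,\qquad\mathbb E|\phi'(x)|\le Cs\nu/\rho^2 .
\]
Since $\sup_{I_j}|\phi|\le\rho^{-1}\int_{I_j}|\phi|+\int_{I_j}|\phi'|$, summing over entries and intervals gives $\mathbb E\sup_x\|\Sigma(x)-m(x)I\|_2\le Ck^3s\nu/\rho$. By Markov's inequality, this supremum is at most $\gamma/2$ except with probability $C/N$.

For $x\in I_j$, the $j$th largest eigenvalue of $\Lambda_1+sZ_1+\Sigma(x)$ is continuous in $x$. It lies within $\gamma/2$ of $\mu_j+m(x)$, and hence within $\nu$ of $\lambda_j$. So it equals $x$ at some point $\lambda_j'$. At that point the Schur complement of $B-x$ in $A'-x$ is singular, so $\lambda_j'$ is an eigenvalue of $A'$. Moreover $|\lambda_j'-m(\lambda_j')-\mu_j|\le\gamma/2$, which gives
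\[
|\mu_i-\mu_j|\le\gamma+(1+N^{-2})|\lambda_i'-\lambda_j'| .
\]
Both separation bounds follow. The $\lambda_j'$ are distinct and lie outside $E^{3\nu}$, and by Weyl's inequality $n-k$ eigenvalues of $A'$ lie in $E^{3\nu}$.
\end{proof}

Let $u_j'$ be a unit eigenvector of $A'$ for $\lambda_j'$. The starting vector and the bins are independent of $A'$. Hence, with probability $1-C/N$, Lemma~\ref{lem:split} holds together with the following:
\begin{equation}\label{eq:good}
\|x_0\|_2\le2\sqrt n,\qquad|x_0^Tu_j'|\ge N^{-2},\qquad\dist(\lambda_j',\text{bin endpoints})\ge\nu N^{-2}.
\end{equation}
For the rest of the section we work on this event and assume $q\le N^5$.

\subsection{Polynomials to subspaces: Constructing the filters}

We say that $u_i'$ is \emph{resolved} if $\dist(u_i',\mathcal K_q)\le N^{-63}$. By \eqref{eq:good}, it is enough to find a polynomial $p_i$ of degree less than $q$ with
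\begin{equation}\label{eq:filter}
p_i(\lambda_i')=1,\qquad p_i(\lambda_j')=0\quad(j\ne i),\qquad|p_i|\le N^{-66}/\sqrt n\ \text{ on }E^{3\nu}.
\end{equation}
We get these polynomials by the usual device of placing zeros at the quantiles of a measure.

\begin{lemma}\label{lem:disc}
Let $1\le d\le N^5$ be an integer, and let $w_1,\dots,w_l$, $l\ge0$, be distinct real points outside $E$. Suppose that $\Phi=d\,g-\sum_jg(\cdot,w_j)$ is nonnegative near $E$. Then there is a real polynomial $p$ of degree $d$ that vanishes at the $w_j$, satisfies $|p|\le N^{41}$ on $E^{3\nu}$, and satisfies $|p(x)|\ge N^{-3}e^{\Phi(x)}$ for all $x\in[-2,2]$ with $\dist(x,E)\ge\rho/2$.
\end{lemma}

\begin{proof}
Near $E$, the function $\Phi$ is continuous and nonnegative, and it vanishes on $E$. So it has the sub-mean value property on $E$ and is subharmonic on $\mathbb C$. Since $\Phi=d\ln|z|+O(1)$ at infinity, the Riesz decomposition gives
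\[
\Phi(z)=c+\sum_j\ln|z-w_j|+\int_E\ln|z-t|\,d\mu(t)
\]
for a positive measure $\mu$ of mass $d-l$. For $a=1,\dots,d-l$, let $t_a\in E$ be the least $t$ with $\mu((-\infty,t])\ge a$. Define $p(z)=e^c\prod_j(z-w_j)\prod_a(z-t_a)$.

The distribution functions of $\mu$ and of the counting measure of the $t_a$ differ by at most one. Integration by parts shows that $|\sum_a\phi(t_a)-\int\phi\,d\mu|$ is at most the total variation of $\phi$ on $[-1,1]$, for every continuous $\phi$.

For $x\in E^{3\nu}$ take $\phi(t)=\ln|x+\mathrm i\nu-t|$, whose variation is at most $2\ln(3/\nu)$. The zeros of $p$ are real, so
\[
|p(x)|\le|p(x+\mathrm i\nu)|\le(3/\nu)^2e^{d\,g(x+\mathrm i\nu)}\le N^{41},
\]
where $d\,g(x+\mathrm i\nu)\le1$ by Lemma~\ref{lem:green}(ii). For the lower bound take $\phi(t)=\ln\max\{|x-t|,\rho/2\}$. It agrees with $\ln|x-t|$ on $E$ and has variation at most $2\ln(6/\rho)$.
\end{proof}

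\begin{lemma}\label{lem:resolved}
\begin{enumerate}
\item[(i)] If $q\ge(1+C\kappa)q_\star$, then every $u_i'$ is resolved.
\item[(ii)] If $q\ge k+(1+C\kappa)kh/g(\lambda_i)$, then $u_i'$ is resolved.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $z$ lie on the circle $|z-\lambda_i'|=\gamma$. We claim that, for every $j$,
\begin{equation}\label{eq:compare}
g(z,\lambda_j')\le(1+C\kappa)\min\{h,g(\lambda_i,\lambda_j)\}+CN^{-2}.
\end{equation}
Lemma~\ref{lem:split} gives $|z-\lambda_j'|\ge\gamma$, so $g(z,\lambda_j')\le h+C\ln N$ by Lemma~\ref{lem:green}(iii). This proves \eqref{eq:compare} whenever $g(\lambda_i,\lambda_j)\ge h-C\ln N$. That case includes all pairs with $|\lambda_i-\lambda_j|<sN^3$. For the other pairs, Lemma~\ref{lem:split} gives $|z-\lambda_j'|\ge(1-CN^{-2})|\lambda_i-\lambda_j|$. Also $g_0(z,\lambda_j')$ is within $C\nu/\rho$ of $g_0(\lambda_i,\lambda_j)$. Hence $g(z,\lambda_j')\le g(\lambda_i,\lambda_j)+CN^{-2}$, and \eqref{eq:compare} holds for these pairs too.

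Sum \eqref{eq:compare} over $j$, and note that $q_\star g(\lambda_i)\ge h$. We obtain
\[
\sum_jg(z,\lambda_j')\le(1+C\kappa)\,q_\star\,g(\lambda_i).
\]
We also have $g(z)\ge(1-N^{-2})g(\lambda_i)$, $N^{-2}\le\kappa$, and $\kappa h=\frac12\ln N$. So, if the constant in the hypothesis is large enough,
\[
\Phi=q\,g-\sum_jg(\cdot,\lambda_j')\ \ge\ 112\ln N\quad\text{on all $k$ circles.}
\]
Outside $E$ and the $k$ discs, $\Phi$ is harmonic. It vanishes on $E$ and tends to $+\infty$ at infinity. By the minimum principle it is nonnegative there, so Lemma~\ref{lem:disc} provides a polynomial $p$ of degree $q$.

The function $\Phi(z)-\ln|z-\lambda_i'|$ is harmonic on the $i$th disc. It is at least $\ln(N^{112}/\gamma)$ on the boundary, and therefore at the center. Letting $x\to\lambda_i'$ in Lemma~\ref{lem:disc} gives $|p'(\lambda_i')|\ge N^{109}/\gamma\ge N^{109}\sqrt n$. Thus
\[
p_i(x)=\frac{p(x)}{(x-\lambda_i')\,p'(\lambda_i')}
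\]
satisfies \eqref{eq:filter}.

(ii) Apply Lemma~\ref{lem:disc} with $l=0$ and $d=q-k$, and let
\[
p_i(x)=\frac{p(x)}{p(\lambda_i')}\prod_{j\ne i}\frac{x-\lambda_j'}{\lambda_i'-\lambda_j'} .
\]
On $E^{3\nu}$ we have $|p_i|\le N^{44}e^{-d\,g(\lambda_i')}(3N^{25}\sqrt n)^{k-1}$. By choosing the constant in the hypothesis we can ensure $d\,g(\lambda_i')\ge kh+200k\ln N$, and then \eqref{eq:filter} holds.
\end{proof}

\subsection{Polynomials to subspaces: Extracting the approximation}

\begin{lemma}\label{lem:extract}
The output of Algorithm~\ref{alg} satisfies $\|AW-W\Theta\|_F\le N^{-17}$. Suppose that $u_j'$ is resolved whenever $|\lambda_j'-\lambda_i|\le\rho/2$. Then every unit eigenvector $u$ of $A$ for $\lambda_i$ satisfies $\dist(u,\range(W))\le N^{-18}$.
\end{lemma}

\begin{proof}
A column of $W$ has the form $Vy$ with $y\in\mathcal W_J$. If $\theta$ is the midpoint of $J$, then $\|(T-\theta)y\|_2\le\nu$ and $|r^Ty|=|r_J^Ty|\le\nu$. Hence $\|(A-\theta)Vy\|_2\le5\nu$. There are at most $N^5$ columns, which gives the first claim.

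Suppose that $\|u_j'-Vy\|_2\le\xi=N^{-63}$. Then $\|(A'-\lambda_j')Vy\|_2\le3\xi$, so both $\|(T-\lambda_j')y\|_2$ and $|r^Ty|$ are at most $3\xi$. Let $J$ be the bin containing $\lambda_j'$, and let $y_J$ be the projection of $y$ onto $\mathcal Y_J$. By \eqref{eq:good}, $\|y-y_J\|_2\le3\xi N^2/\nu$. Since $\|r\|_2\le2$,
\[
|r_J^Ty_J|=|r^Ty_J|\le9\xi N^2/\nu .
\]
The direction $r_J$ is removed only when $\|r_J\|_2>\nu$, so $\dist(y_J,\mathcal W_J)\le9\xi N^2/\nu^2$. Altogether, $\dist(u_j',\range(W))\le\nu$.

Finally, $\|(A'-\lambda_i)u\|_2\le3\nu$. So the component of $u$ on eigenvalues of $A'$ farther than $\rho/2$ from $\lambda_i$ has norm at most $6\nu/\rho$. The rest of $u$ lies in the span of at most $k$ resolved eigenvectors. Its distance from $\range(W)$ is at most $\sqrt k\,\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Apply Lemma~\ref{lem:transfer} with $t=\sigma_{k+1}(f(A))\le\max_E|f|$. The columns of $U_t$ are the eigenvectors of the $k$ outliers. By Lemmas~\ref{lem:resolved}(i) and~\ref{lem:extract},
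\[
\|f(A)-F\|_2\le t+3\big(\delta/5+N^{-16}\big)+kN^{-36}\le t+\delta .\qedhere
\]
\end{proof}

\section{Good algorithms imply good polynomials}\label{sec:lower}

In this section we prove the following result, which is also a lower bound for computing eigenvectors.

\begin{theorem}\label{thm:lower}
Assume \eqref{eq:N} and let $q\le(1-C\kappa)q_\star$. There is a diagonal $\Lambda\in\mathcal A_n(\mathcal P)$ with the following property. Let $A=U\Lambda U^T$ for a Haar orthogonal $U$, and let $U_1$ be the $k$ columns of $U$ that belong to the outliers. If an algorithm makes $q$ adaptive products with $A$ and returns $W_0\in\R^{n\times N}$ with orthonormal columns, then
\[
\Pr\big[\sigma_k(U_1^TW_0)\ge1/N\big]\le1/N .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Choose $W_0$ whose range contains $\range(F)$. If $\|f(A)-F\|_2\le\tau$, then $\|(I-W_0W_0^T)f(A)U_1\|_2\le\tau$. Since $\tau+\delta\le|f(\lambda_j)|\le1$, it follows that $\|(I-W_0W_0^T)U_1\|_2\le\tau/(\tau+\delta)\le1-\delta$. Thus $\sigma_k(U_1^TW_0)^2\ge\delta\ge1/N$. By Theorem~\ref{thm:lower} this has probability at most $1/N$ on average over $A$, and hence for some $A$.
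\end{proof}

\subsection{Algorithms to polynomials: The recurrence}

We may fix the algorithm's random choices. Let $v_1,\dots,v_q$ be its queries, let $v_{q+1},\dots,v_m$ be the columns of $W_0$, where $m=q+N$, and put $\tilde v_t=U^Tv_t$. The next lemma is a variant of the simulation argument in \cite{Chewi}.

\begin{lemma}\label{lem:lift}
There is a coupling of $U$ with a standard Gaussian matrix $G\in\R^{n\times m}$ under which, for every $t\le m$,
\[
\tilde v_t\in\range(G)+\operatorname{span}\{\Lambda\tilde v_a:\ a<t,\ a\le q\}.
\]
\end{lemma}

\begin{proof}
We reveal $U$ gradually. At each stage $U^T$ is known on a subspace $\mathcal S$, initially $\{0\}$. Conditionally on everything revealed so far, it acts as a Haar isometry from $\mathcal S^\perp$ onto $(U^T\mathcal S)^\perp$. This property is preserved when we reveal the image or the preimage of a known vector.

At step $t$, the vector $v_t$ is known. If $v_t\notin\mathcal S$, its normalized component orthogonal to $\mathcal S$ is mapped to a uniformly random unit vector in $(U^T\mathcal S)^\perp$. We generate this vector by projecting the $t$th column of $G$, which has not been used before, and normalizing. We then add $v_t$ to $\mathcal S$.

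Now $\Lambda\tilde v_t$ is known. If $t\le q$, we reveal its preimage under $U^T$, which is the answer $Av_t$, and add it to $\mathcal S$. After step $m$ we complete $U$ at random. The space $U^T\mathcal S$ only ever grows by a column of $G$ or by a vector $\Lambda\tilde v_t$ with $t\le q$, and the claim follows.
\end{proof}

Write $G_i$ for the $i$th row of $G$, and $\widetilde V=[\tilde v_1,\dots,\tilde v_q]$. For any $X\in\R^{N\times k}$, Lemma~\ref{lem:lift} gives
\[
\widetilde V=GB+\Lambda\widetilde VT,\qquad U^TW_0X=GD+\Lambda\widetilde VS
\]
for some matrices $B,D,S,T$, where $T$ is $q\times q$ and strictly upper triangular. Solving row by row, we find that the $i$th row of $U^TW_0X$ is $G_iP(\Lambda_{ii})$, where
\begin{equation}\label{eq:P}
P(x)=D+xB(I-xT)^{-1}S
\end{equation}
is an $m\times k$ matrix polynomial of degree at most $q$.

A $k\times k$ determinant formed from an arbitrary matrix polynomial of degree $q$ can have degree $kq$. For $P$ the degree stays at most $q$. In the language of systems theory, \eqref{eq:P} is a realization with $q$ states.

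\begin{lemma}\label{lem:degree}
For all constant $Y_0\in\R^{k\times k}$ and $Y_1\in\R^{k\times m}$, the polynomial $\det(Y_0+Y_1P(x))$ has degree at most $q$.
\end{lemma}

\begin{proof}
Since $\det(I-xT)=1$, taking a Schur complement gives
\[
\det(Y_0+Y_1P(x))=\det\begin{bmatrix}I-xT&S\\-xY_1B&Y_0+Y_1D\end{bmatrix}.
\]
Only the first $q$ columns depend on $x$, and they are affine in $x$.
\end{proof}

\subsection{Algorithms to polynomials: The determinant bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\emph{The hard spectrum.} Recall that $q\le4N^4$, so $m\le N^5$. The set $E$ has at most $2N$ intervals. In each of them take the $q+1$ Chebyshev nodes of the first kind. By discrete orthogonality, a vector polynomial $p$ of degree at most $q$ satisfies
\begin{equation}\label{eq:cheb}
\max\|p(x)\|_2^2\le2\sum_{\text{nodes }x_a}\|p(x_a)\|_2^2
\end{equation}
on each interval. Let the first $k$ diagonal entries of $\Lambda$ be the outliers. Distribute the other $n-k$ as evenly as possible among the nodes, so that each node has multiplicity at least $n_0=n/(8N^6)$.

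With probability at least $1-1/N$, the following two events occur. First, for each node, the rows of $G$ that belong to it form a matrix whose smallest singular value is at least $\sqrt{n_0}/2$. This follows from the Gaussian bounds in \cite{DS} and a union bound, because $n_0$ exceeds $m$ by a large power of $N$. Second, the matrix $G_{\rm top}$ of the first $k$ rows has norm at most $N^4$, by Markov's inequality.

We assume these events and $\sigma_k(U_1^TW_0)\ge1/N$, and we derive a lower bound on $q$.

\emph{An interpolation problem.} Take $X=(U_1^TW_0)^\dagger$ in \eqref{eq:P}. Then $U^TW_0X$ has norm at most $N$, and its first $k$ rows form the identity. The rows that belong to a node $x_a$ show that $\|P(x_a)\|_2\le2N/\sqrt{n_0}$. By \eqref{eq:cheb}, $\|P(x)\|_2\le N^7/\sqrt n$ on $E$. Therefore the $k\times k$ matrix polynomial $R=G_{\rm top}P$ satisfies
\[
\|R(x)\|_2\le\eta:=N^{11}/\sqrt n\quad(x\in E),\qquad e_j^TR(\lambda_j)=e_j^T\quad(j\le k).
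\]

\emph{Expanding the identity.} For $J\subset\{1,\dots,k\}$, let $p_J$ be the determinant of the matrix whose rows in $J$ come from $R$ and whose other rows come from $I-R$. The determinant is linear in each row, so
\[
1=\det\big(R+(I-R)\big)=\sum_Jp_J .
\]
Each $p_J$ has three properties.
\begin{itemize}
\item It has degree at most $q$, by Lemma~\ref{lem:degree}.
\item It is divisible by $\prod_{j\notin J}(x-\lambda_j)$, because row $j$ of $I-R$ vanishes at $\lambda_j$.
\item It is at most $\eta^{|J|}(1+\eta)^k$ in absolute value on $E$, by Hadamard's inequality.
\end{itemize}
Apply Lemma~\ref{lem:green}(i) to each $p_J$ at $z=\lambda_i$ and sum over $J$. This gives
\begin{equation}\label{eq:key}
1\le(1+\eta)^k\,e^{q\,g(\lambda_i)}\prod_{j=1}^k\Big(\eta+e^{-g(\lambda_i,\lambda_j)}\Big).
\end{equation}
For $a\in(0,\infty]$ we have $\eta+e^{-a}\le(1+1/k)\max\{k\eta,e^{-a}\}$. Also $\ln(1/(k\eta))\ge(1-24\kappa)h$. Taking logarithms in \eqref{eq:key}, we obtain
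\[
q\,g(\lambda_i)\ge(1-24\kappa)\sum_j\min\{h,g(\lambda_i,\lambda_j)\}-2 .
\]
The sum is at least $h$ and $\kappa h\ge1$, so $q\ge(1-26\kappa)q_\star$. This contradicts the hypothesis when $C>26$.
\end{proof}

\section{The worst case and examples}\label{sec:examples}

\begin{proof}[Proof of Corollary~\ref{cor:worst}]
We take $N=\lceil\ln n\rceil$ and let $n\to\infty$, so that $\kappa\to0$. We use repeatedly that enlarging a set decreases its Green's function.

For the lower bound, fix a pair $(\sigma,x)$ in the definition of $\Gamma(\delta)$. Let $E=E_\sigma^{\rho}\cap K$ and $\lambda_1=\dots=\lambda_k=x$. For small $\rho$ this is a profile, and
\[
\tau=(1+\varepsilon)\max_E|f|+\delta<|f(x)| .
\]
A correct algorithm has error at most $\tau$ on $\mathcal A_n(\mathcal P)$. Theorem~\ref{thm:main}(ii), applied with a sufficiently small fixed margin in place of $\delta$, gives $Q_n\ge(1-o(1))kh/g(x)\ge(1-o(1))kh/g_\sigma(x)$.

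For the upper bound, let $\theta=(\delta-\delta')/4$. Fix a small $\rho$ such that $f$ varies by at most $\theta$ over distances up to $(k+1)\rho$. Given $A$, let $\sigma=\sigma_{k+1}(f(A))$. At most $k$ eigenvalues lie outside $E_\sigma$. So for some $l\in\{1,\dots,k+1\}$, no eigenvalue has its distance from $E_\sigma$ in $(l\rho,(l+1)\rho]$. Put $E=E_\sigma^{l\rho}\cap K$. Then $E\subset E_{\sigma+\theta}$, and $A$ has a profile on $E$ of resolution $\rho$ with at most $k$ outliers. (If there are none, only the residual bound of Lemma~\ref{lem:extract} is needed below.)

Let $t=(1+\varepsilon)(\sigma+\theta)+\delta'+\theta$. An eigenvalue with $|f|>t$ is an outlier $\lambda_i$. If $|\lambda_j'-\lambda_i|\le\rho/2$, then $|f(\lambda_j)|>t-\theta$, and hence $g(\lambda_j)\ge g_{\sigma+\theta}(\lambda_j)\ge\Gamma(\delta')$. The same continuity of $f$ and Lemma~\ref{lem:green}(ii) show that $\Gamma(\delta')>0$. By Lemma~\ref{lem:resolved}(ii), all such $u_j'$ are resolved after $(1+o(1))kh/\Gamma(\delta')$ products. Lemmas~\ref{lem:extract} and~\ref{lem:transfer} now give error at most $t+o(1)$, uniformly in $A$. For large $n$ this is at most $t+\theta\le(1+\varepsilon)\sigma+\delta$.
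\end{proof}

\begin{example}[Operator monotonicity is not needed]
Let $f$ be nonnegative and non-decreasing on $K=[0,1]$. Each $E_\sigma$ is an interval $[0,a]$, whose Green's function at $b>a$ is $2\arcosh\sqrt{b/a}$. Therefore
\[
\Gamma(\delta)=2\arcosh\sqrt{\varrho},\qquad\varrho=\inf\{b/a:\ f(b)>(1+\varepsilon)f(a)+\delta\}.
\]
If $f$ is concave, then $f(b)/f(a)\le b/a$, so $\varrho\ge1+\varepsilon$. Thus every concave $f$ obeys the bound that holds for $f(x)=x$. This includes truncations such as the one for which the transfer principle of \cite{PMM} fails.
\end{example}

\begin{example}[Powers and exponentials]
As $\delta\to0$, we have $\varrho\to(1+\varepsilon)^{1/\alpha}$ for $f(x)=x^\alpha$, and $\varrho\to(1-\ln(1+\varepsilon)/\beta)^{-1}$ for $f(x)=e^{\beta(x-1)}$ with $\beta\ge1$. For small $\varepsilon$, the respective costs are approximately
\[
\tfrac14k\sqrt{\alpha/\varepsilon}\,\ln n\qquad\text{and}\qquad\tfrac14k\sqrt{\beta/\varepsilon}\,\ln n .
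\]
So no algorithm can remove the factor $\sqrt\beta$ for the exponential.
\end{example}

\begin{example}[A block cannot replace the perturbation]\label{ex:block}
Take the last profile in Table~\ref{table}, with $k\ge2$ fixed and $n\to\infty$. Here $g(\frac12(1+k^{-2}))=\Theta(1/k)$ and $g(1)=\Theta(1)$, so $q_\star=\Theta(k\ln n)$.

Consider a method whose output lies in a block Krylov space of $A$ with a Gaussian starting block of size $b$ and depth $d$. The projection of this space onto the eigenspace of $1$ has dimension at most $b$, so the method needs $b\ge k-1$. Suppose it succeeds with $bd\le N^4$. The proof of Theorem~\ref{thm:lower} then applies with $G$ equal to the starting block in the eigenbasis and with $P$ of degree at most $d$. The diagonal entry of $R$ that belongs to the simple outlier equals $1$ there and is at most $\eta$ on $E$. Lemma~\ref{lem:green}(i) forces $d=\Omega(k\ln n)$. In every case, the method uses $\Omega(k^2\ln n)$ products.
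\end{example}

\section{Conclusion}

In high dimension, the number of matrix-vector products needed for a near-optimal low-rank approximation to $f(A)$ in the operator norm is given by \eqref{eq:qstar}, whatever the function and the profile. A single run of perturbed Lanczos attains it for all functions at once. It remains open to find the analogous formula for the Frobenius and nuclear norms, where the multiplicities inside $E$ matter, and for dimensions comparable to the number of products. We also do not know whether a perturbation that is cheaper to apply attains the same constant.

\end{document}
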